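\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[center]{titlesec}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}
\setlength{\baselineskip}{13pt}

\title{Symplectic Four-Manifolds of Almost Constant Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
For every $\varepsilon>0$ we construct a closed symplectic $4$-manifold which carries a Riemannian metric with sectional curvature in $[-1-\varepsilon,-1]$. It is symplectic for both orientations, and its finite coverings dominate all closed oriented $4$-manifolds. Hence the quarter-pinching bound for K\"ahler manifolds has no symplectic counterpart, and LeBrun's vanishing conjecture for hyperbolic $4$-manifolds does not extend to any nontrivial pinching.\\

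\noindent{\bf AMS Classification (2020):} 53D05, 53C20, 57K43.

\section{Main results}

The Chern--Hopf conjecture predicts that $(-1)^n\chi(M)>0$ for a closed negatively curved manifold $M$ of dimension $2n$. It is known for $n\le 2$ \cite{Chern}. Gromov \cite{Gromov} proved it when $M$ has a K\"ahler structure, which need not be related to the negatively curved metric. He used the fact that the K\"ahler form has a bounded primitive on the universal covering. Cao--Xavier \cite{CX} and Jost--Zuo \cite{JZ} treated nonpositive curvature. A symplectic form on a negatively curved manifold has such a primitive too, and Tan, Wang and Zhou \cite{TWZ} proposed to carry the theory over to symplectic manifolds.

This proposal raises an existence problem. Apart from Gromov's K\"ahler class, are there any closed symplectic manifolds of negative curvature? To our knowledge, none has appeared in the literature.

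\begin{defi}
A closed manifold is called $\varepsilon$-pinched if it has a Riemannian metric whose sectional curvature satisfies $-1-\varepsilon\le K\le -1$.
\end{defi}

In the K\"ahler case pinching is very restricted. By Hern\'andez \cite{Her} and Yau--Zheng \cite{YZ}, a closed K\"ahler manifold of complex dimension at least two is not $\varepsilon$-pinched for any $\varepsilon<3$. For symplectic $4$-manifolds the case $\varepsilon=0$ is a well-known open problem (see Reid \cite{Reid}). LeBrun \cite{LeBrun} conjectured that the Seiberg--Witten invariants of closed hyperbolic $4$-manifolds vanish, and by Taubes \cite{Taubes} this would exclude symplectic forms. Agol and Lin \cite{AL} verified the vanishing for some examples. In the other direction, Lin and Martelli \cite{LM} recently found closed symplectic $4$-manifolds which are the underlying spaces of hyperbolic orbifolds with cone angle $\pi$. They report a serious obstruction to lifting the symplectic structure to a manifold covering of the orbifold.

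Our first result shows that symplectic manifolds obey no pinching bound at all.

\begin{theo}\label{main1}
For every $\varepsilon>0$ there is a closed connected smooth $\varepsilon$-pinched $4$-manifold $M_\varepsilon$ which admits symplectic forms inducing each of its two orientations.
\end{theo}

\begin{defi}
A closed oriented manifold $M$ dominates a closed connected oriented manifold $Y$ of the same dimension if there is a map $M\to Y$ of nonzero degree.
\end{defi}

Ontaneda \cite{Ont} proved that every closed oriented smooth manifold is dominated by an $\varepsilon$-pinched one. Fine and Panov \cite{FP} proved that in even dimensions it is dominated by a symplectic one. In dimension four we obtain both properties at once.

\begin{theo}\label{main2}
The manifold $M_\varepsilon$ can be chosen so that every closed connected oriented $4$-manifold is dominated by a finite covering of $M_\varepsilon$. In particular, every such manifold is dominated by an $\varepsilon$-pinched symplectic manifold.
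\end{theo}

\begin{cor}\label{main3}
The manifolds $M_\varepsilon$ are aspherical and symplectic hyperbolic in the sense of {\rm\cite{TWZ}}. They have nonzero Seiberg--Witten invariants for both orientations. No compact K\"ahler surface dominates $M_\varepsilon$, so no finite covering of $M_\varepsilon$ is homotopy equivalent to a compact K\"ahler manifold.
\end{cor}

\begin{rem}\rm
1) We start from an observation of Martelli \cite{Mar}: a product of two surfaces can contain disjoint Lagrangian tori with hyperbolic complement. Branching to high order along these tori gives long Dehn fillings, as in \cite{Sch,And}. Such fillings cannot be negatively curved, because the tori survive in them. We remove the tori by branching again, along a sparse surface which crosses each of them positively. The selection of this surface and the metric near the crossings are the main new points.

2) Several tools are borrowed. Branching to destroy flats is familiar in group theory \cite{Brady}. Our metric combines the smoothing of Gromov--Thurston \cite{GT} with slowly varying warped products of the kind used in \cite{Ont}. The perturbation of the symplectic form follows ideas of Thurston \cite{Th} and Gompf \cite{Gompf}. Theorem \ref{main2} uses a theorem and an argument of Gaifullin \cite{Gai}.

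3) As in Gromov's theorem, the metric is not required to be compatible with the symplectic form. We do not prove new cases of the Chern--Hopf conjecture, and we do not settle the case $\varepsilon=0$.
\end{rem}

\begin{ques}
Do $\varepsilon$-pinched symplectic manifolds exist for all $\varepsilon>0$ in every even dimension?
\end{ques}

\section{Lagrangian tori and hyperbolic cusps}

Indices of generators are taken in $\ZZ/5$. Let $W$ be the right-angled Coxeter group on ten involutions $a_k,b_k$, in which all pairs commute except
$$
\{a_k,a_{k+1}\},\qquad \{b_k,b_{k+2}\},\qquad \{a_k,b_k\}.
$$
These pairs are the edges of the Petersen graph. The group $W$ is the reflection group of a right-angled polytope $P\subset\HH^4$ of finite volume \cite{PV}. We name the facets after the generators. The Gram matrix of their unit normals is $I-A$, where $A$ is the adjacency matrix of the Petersen graph. There are five ideal vertices $v_k$. The link of $v_k$ is a cube whose pairs of opposite faces are
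\begin{equation}\label{cube}
\{a_{k+2},a_{k-2}\},\qquad\{b_{k+1},b_{k-1}\},\qquad\{a_k,b_k\}.
\end{equation}
The dihedral group $D$ of maps $j\mapsto \pm j+k$ acts on $P$ by isometries. Write $\sigma_k$ for $j\mapsto 2k-j$. The ten unit normals span a lattice in $\RR^{4,1}$ preserved by $W\rtimes D$, so we may regard $W\rtimes D$ as a subgroup of $GL_5(\ZZ)$.

Let $Q$ and $Q'$ be regular right-angled hyperbolic pentagons. Label the sides of $Q$ so that $a_k$ meets $a_{k\pm2}$, and those of $Q'$ so that $b_k$ meets $b_{k\pm1}$. The five squares $Z_k=a_k\times b_k$ in $Q\times Q'$ are pairwise disjoint.

\begin{lem}\label{poly}
{\rm(cf.\ \cite{Mar})} There is a $D$-equivariant homeomorphism $P\cong (Q\times Q')\setminus\bigcup_k Z_k$ which preserves the labels of the facets.
\end{lem}
\begin{proof}
Use Klein models for $P$, $Q$ and $Q'$. Truncate $P$ at the five $v_k$, and $Q\times Q'$ along the five $Z_k$, in a $D$-invariant way. We get two simple polytopes. By (\ref{cube}), the dual complex of each is the join of two $5$-cycles with the five edges $a_kb_k$ subdivided. Barycentric subdivision gives an equivariant PL homeomorphism between them. In both spaces each remaining end is a cube times a half-open interval, so the map extends.
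\end{proof}

Take $32$ copies $Q_e$ of $Q$, where $e\in\{\pm1\}^5$. Glue $Q_e$ to $Q_{e'}$ along $a_k$ if $e$ and $e'$ differ only in the $k$-th place. The result is a closed orientable hyperbolic surface $\Sigma$. The sides $a_k$ form disjoint simple closed geodesics, called \emph{walls of type $k$}. Along such a wall $e_{k\pm1}$ are constant, while $e_{k\pm2}$ take all values.

The fixed set of $\sigma_k$ in $Q$ is the segment $d_k$ from the midpoint of $a_k$ to the vertex $a_{k-1}\cap a_{k+1}$. Its copies form simple closed geodesics, called \emph{diagonals of type $k$}. A diagonal visits four pentagons, changing alternately the sign $e_k$ and the pair of signs $e_{k\pm1}$. Thus it crosses two different walls of type $k$, each once and orthogonally.

\begin{lem}\label{surface}
(1) The walls can be cooriented, and the diagonals oriented, so that each diagonal crosses the walls of its own type in the positive direction.

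(2) There is $\phi\in H^1(\Sigma;\ZZ)$ whose value on every wall lies in $\{\pm1,\pm3\}$, and such that every wall is crossed by a diagonal $\delta$ of the same type with $\phi(\delta)=0$.
\end{lem}
\begin{proof}
(1) Coorient a wall of type $k$ towards the side where $e_ke_{k+1}=1$. Along a diagonal of type $k$ this product changes sign alternately at such a wall and at a vertex. So the two crossings have the same direction.

(2) The dual cell structure identifies $\Sigma$ with the union of those $2$-faces of $[-1,1]^5$ which are parallel to some $(x_i,x_{i+2})$-plane. The form
$$
\phi=\frac14\sum_i x_{i+1}(1+x_{i-1})\,dx_i
$$
has constant coefficients on each of these faces, and its integrals over the edges are integers. So it defines an integral class. A wall is homotopic to the boundary of a square in some $(x_i,x_{i+1})$-plane. There the integral is $\pm(e_{i+2}-e_{i-1}-1)$, as required.

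The diagonal of type $k$ through $Q_e$ is homotopic to the edge loop which changes the coordinates $k,k+1,k-1,k,k+1,k-1$ in turn. The edges in the directions $k$, $k+1$, $k-1$ contribute respectively
$$
-e_ke_{k+1},\qquad e_ke_{k+1}e_{k+2},\qquad e_ke_{k-1}(1+e_{k-2}).
$$
The sum is zero if $e_{k+2}=1$ and $e_{k-2}=-1$. Every wall of type $k$ borders such a pentagon.
\end{proof}

Build $\Sigma'$ from $Q'$ in the same way. The segment $d'_k$ now joins $b_k$ to $b_{k-2}\cap b_{k+2}$. The relabelling $a_k\mapsto b_{2k}$ identifies $\Sigma$ with $\Sigma'$, so Lemma \ref{surface} also holds for $\Sigma'$, with a class $\phi'$.

Put $X_0=\Sigma\times\Sigma'$. Let $L\subset X_0$ be the union of the disjoint tori $\alpha\times\alpha'$, where $\alpha$ and $\alpha'$ are walls of the same type. Lemma \ref{poly} gives
$$
X_0\setminus L\cong\HH^4/\Gamma_0,\qquad \Gamma_0=\ker\big(W\to(\ZZ/2)^{10}\big).
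$$
The pair $(\phi,\phi')$ defines a homomorphism $\Phi:\Gamma_0\to\ZZ^2$.

A \emph{cusp point} is a $W$-translate $\xi$ of some $v_k$. Its stabilizer in $\Gamma_0$ is $\ZZ^3$. It has a basis of orthogonal translations $\lambda,\lambda',\mu$, conjugate to $(a_{k+2}a_{k-2})^2$, $(b_{k+1}b_{k-1})^2$ and $(a_kb_k)^2$. The first two run along the walls $\alpha,\alpha'$, and $\mu$ is a meridian of $\alpha\times\alpha'$. Therefore
\begin{equation}\label{Phi}
\Phi(\lambda)=(n,0),\qquad\Phi(\lambda')=(0,n'),\qquad\Phi(\mu)=0,\qquad n,n'\in\{\pm1,\pm3\}.
\end{equation}
On a horoball centred at $\xi$ we write the hyperbolic metric as
\begin{equation}\label{horo}
g_\HH=du^2+e^{-2u}\big(|dx|^2+d\theta^2\big),\qquad u\ge0,\ x\in\RR^2,\ \theta\in\RR,
\end{equation}
where $\lambda,\lambda'$ translate $x$ and $\mu$ translates $\theta$.

\begin{defi}
A good torus is a product $\delta\times\delta'\subset X_0$ of diagonals of the same type with $\phi(\delta)=\phi'(\delta')=0$. A good plane is a component of the preimage in $\HH^4$ of $(\delta\times\delta')\setminus L$, for a good torus $\delta\times\delta'$.
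\end{defi}

\begin{lem}\label{planes}
(1) A good plane is the fixed plane of an involution in $W\rtimes D$, and $\Phi$ vanishes on its stabilizer in $\Gamma_0$.

(2) Every cusp point lies at infinity of a good plane. There is a $W$-invariant family of disjoint horoballs at the cusp points such that each good plane meeting one of them has the form $\{x=x_0\}$.

(3) If two lifts of one good torus have the cusp point $\xi$ at infinity, they differ by an element of $\langle\lambda,\lambda'\rangle$.
\end{lem}
\begin{proof}
The fixed set of $\sigma_k$ in $Q\times Q'$ is $d_k\times d_k'$. By equivariance in Lemma \ref{poly}, a good plane is the fixed set of a conjugate of some $\sigma_k$. Since $\phi$ and $\phi'$ vanish on a good torus, (1) follows.

The segment $d_k$ meets $a_l$ only for $l\in\{k,k\pm1\}$, and $d_k'$ meets $b_l$ only for $l\in\{k,k\pm2\}$. Hence a good torus meets only components of $L$ of its own type. It meets each of them transversally, in at most one point. By Lemma \ref{surface} every component of $L$ meets a good torus. Finally, $\sigma_k$ acts on the cube (\ref{cube}) as the half-turn about an axis parallel to $\mu$. These facts give (2), for small horoballs, and (3).
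\end{proof}

\section{Sparse surfaces and branched coverings}

We need a family of good planes which reaches every cusp and whose members are far apart. A congruence subgroup separates each plane from its own translates. Then $\Phi$ separates the different planes without increasing the number of cusps.

\begin{lem}\label{cong}
For every $d>0$ there is a normal subgroup $\Gamma$ of finite index in $W$, contained in $\Gamma_0$, with the following property. If $\Pi$ is a good plane, $\gamma\in\Gamma$, $\Phi(\gamma)=0$ and ${\rm dist}(\Pi,\gamma\Pi)<d$, then $\gamma\Pi=\Pi$.
\end{lem}
\begin{proof}
Let $\Gamma$ consist of the elements of $\Gamma_0$ congruent to $I$ modulo a large integer $q$. Let $\sigma$ be the half-turn about $\Pi$, and put $\sigma'=\gamma\sigma\gamma^{-1}$. Then $h=\sigma'\sigma$ lies in $\Gamma$ and moves some point by less than $2d$. So its eigenvalues have modulus at most $e^{2d}$, and the coefficients of its characteristic polynomial are bounded in terms of $d$. This polynomial is congruent to $(T-1)^5$ modulo $q$. For $q$ large in terms of $d$, it follows that $h$ is unipotent.

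If $h=1$, then $\gamma\Pi=\Pi$. Otherwise $h$ is parabolic, and its only fixed point is a cusp point $\xi$. Both $\sigma$ and $\sigma'$ conjugate $h$ to $h^{-1}$, so both fix $\xi$. Thus $\xi$ lies at infinity of both planes. By Lemma \ref{planes}, $\gamma\Pi=t\Pi$ for some $t\in\langle\lambda,\lambda'\rangle$, and $\Phi(t)=\Phi(\gamma)=0$. Now (\ref{Phi}) gives $t=1$.
\end{proof}

\begin{prop}\label{sparse}
Let $\rho_0>0$. There are a normal subgroup $\Gamma\subset\Gamma_0$ of finite index in $W$, a $W$-invariant family of disjoint horoballs $B_\xi=\{u\ge0\}$, and a constant $c>0$, such that the following holds for all large primes $p$. Put $\Gamma_p=\Gamma\cap\Phi^{-1}(p\ZZ^2)$.

(1) The groups $\Gamma_p$ and $\Gamma$ have the same orbits of cusp points. If the stabilizer of $\xi$ in $\Gamma$ acts on the $x$-plane through the lattice $\Lambda_\xi$, then its stabilizer in $\Gamma_p$ acts through $p\Lambda_\xi$.

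(2) There is a $\Gamma_p$-invariant family $\mathcal P$ of good planes whose closed $\rho_0$-neighbourhoods are pairwise disjoint outside the horoballs $\{u>1\}$.

(3) The members of $\mathcal P$ within distance $\rho_0$ of $B_\xi$ are the planes $\{x=x_0\}$, $x_0\in E_\xi$. Here $E_\xi\subset\RR^2$ is nonempty, and its points are at least $cp$ apart.
\end{prop}
\begin{proof}
Take $\Gamma$ from Lemma \ref{cong} with $d=2\rho_0+1$. Let $B_\xi$ lie at depth $\rho_0+1$ inside the horoball of Lemma \ref{planes}. All constants below are independent of $p$.

By (\ref{Phi}), on the stabilizer of $\xi$ in $\Gamma$ the map $\Phi$ factors through an injection $\Lambda_\xi\to\ZZ^2$. There are finitely many orbits of cusp points. So for large $p$ every $\Lambda_\xi$ maps onto $(\ZZ/p)^2=\Gamma/\Gamma_p$, with kernel $p\Lambda_\xi$. This proves (1).

Let $\xi_1,\dots,\xi_N$ represent the $\Gamma$-orbits of cusp points, and fix a good plane $\Pi_j$ with $\xi_j$ at infinity. Choose $\gamma_j\in\Gamma$ with $\Phi(\gamma_j)\equiv(\lfloor jp/N\rfloor,0)$ modulo $p$, and set
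$$
\mathcal P=\{\gamma\gamma_j\Pi_j:\ \gamma\in\Gamma_p,\ 1\le j\le N\}.
$$
By (1), every cusp point lies at infinity of a member of $\mathcal P$. Give $\gamma\gamma_j\Pi_j$ the label $\Phi(\gamma\gamma_j)\in\ZZ^2$. Different labels are at least $p/N-1$ apart. Two members with the same label have the same $j$, so by Lemma \ref{cong} they are equal or at distance at least $2\rho_0+1$.

Represent $(\phi,\phi')$ by a continuous map $X_0\to\RR^2/\ZZ^2$, and lift it to $F:\HH^4\to\RR^2$. Then $F\circ\gamma=F+\Phi(\gamma)$. On a good torus the map lifts to $\RR^2$, and the torus is compact. So $F$ is bounded on each $\Pi_j$. Consequently, on every member of $\mathcal P$, the function $F$ stays within a fixed distance of the label.

The group $\Gamma_0$ acts cocompactly on the complement of the horoballs $\{u>1\}$. Hence $F$ has bounded oscillation on balls of radius $\rho_0$ centred in this complement. For large $p$ no such ball meets two members with different labels. This proves (2).

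By the choice of $B_\xi$, the members within distance $\rho_0$ of it have the form $\{x=x_0\}$. Two of them are asymptotic, so they have different labels. On the horosphere $u=0$, equivariance gives
$$
|F(x_0,\theta)-F(x_0',\theta)|\le C(1+|x_0-x_0'|).
$$
This proves (3).
\end{proof}

The next lemma is needed only for Theorem \ref{main2}. Let $\Omega$ be the $4$-dimensional permutohedron. It is the simple polytope dual to the barycentric subdivision $\mathcal B$ of the boundary of the $4$-simplex, and it has $30$ facets. Let $\mathcal R$ be the closed oriented manifold obtained by gluing copies of $\Omega$ indexed by $(\ZZ/2)^{30}$, in the way $\Sigma$ was obtained from $Q$. We use the following case of Gaifullin's theorem on universal realisators.

\begin{prop}\label{gai}
{\rm(\cite{Gai})} Every closed connected oriented $4$-manifold is dominated by a finite covering of $\mathcal R$.
\end{prop}

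\begin{lem}\label{dom}
There is a normal subgroup $\Gamma_*\subset\Gamma_0$ of finite index in $W$ such that, for every subgroup $\Gamma'\subset\Gamma_*$ of finite index, the end compactification of $\HH^4/\Gamma'$ maps to $\mathcal R$ with nonzero degree.
\end{lem}
\begin{proof}
We adapt the argument of \cite{Gai} for compact polytopes. Fix a large ball in $\HH^4$. Let $P'$ be the intersection of all half-spaces which contain this ball and are bounded by reflection hyperplanes of $W$. Two chambers in $P'$ are separated only by hyperplanes meeting the ball, so $P'$ consists of finitely many chambers. It is a right-angled polytope, and its reflection group $W'$ has finite index in $W$. Include the ideal vertices in $P'$.

Identify the sphere of directions at the centre of the ball with $|\mathcal B|=\partial\Omega$. The facet $\Omega_v$ of $\Omega$ is then the dual cell of the vertex $v$ of $\mathcal B$. Radial projection ${\rm pr}:\partial P'\to|\mathcal B|$ is a homeomorphism. If the ball is large, each facet $G$ of $P'$ has small image. So ${\rm pr}(G)$ lies in the open star of some vertex $v(G)$.

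For a proper face $H$ of $P'$, the vertices $v(G)$ with $G\supset H$ span a simplex $s(H)$, since their open stars meet. Send $H$ to the face of $\Omega$ dual to $s(H)$, and send $P'$ to $\Omega$. This preserves inclusions, so it defines a simplicial map of barycentric subdivisions $h:P'\to\Omega$ with $h(G)\subset\Omega_{v(G)}$. Both $h(H)$ and ${\rm pr}(H)$ lie in the open star of $s(H)$, which is contractible. By induction over faces, $h|_{\partial P'}$ is homotopic to ${\rm pr}$. Thus $h$ has degree $\pm1$.

The assignment $G\mapsto v(G)$ defines a homomorphism $W'\to(\ZZ/2)^{30}$ which respects the orientation characters. The map $h$ extends equivariantly over all $W'$-translates of $P'$, with values in $\mathcal R$. All these translates are mapped with degree of the same sign. So we may take for $\Gamma_*$ any normal subgroup of finite index in $W$ contained in $\Gamma_0$ and in the kernel of this homomorphism.
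\end{proof}

Fix $\rho_0$, and take $\Gamma$ from Proposition \ref{sparse}. Choose $m_0>0$ with $(a_kb_k)^{m_0}\in\Gamma\cap\Gamma_*$ for all $k$. It is even. For a large prime $p$ put $m=m_0p$.

\begin{prop}\label{cover}
There is a subgroup $\Gamma'\subset\Gamma_p\cap\Gamma_*$ of finite index with the following properties.

(1) The covering $\HH^4/\Gamma'\to X_0\setminus L$ extends to a covering $X\to X_0$ of closed manifolds, branched with order $m/2$ along each component of the preimage $L'$ of $L$.

(2) The closure $S\subset X$ of the image of $\bigcup\mathcal P$ is a closed embedded surface transverse to $L'$. Every component of $S$ meets $L'$, and every component of $L'$ meets $S$.

(3) There is a double covering $M\to X$ branched exactly along $S$.
\end{prop}
\begin{proof}
Let $W_m$ be the Coxeter group obtained from $W$ by adding the relations $(a_kb_k)^m=1$. The kernel of $W\to W_m$ lies in $\Gamma_p\cap\Gamma_*$, because $\Phi$ vanishes on meridians. A set of generators spans a finite subgroup of $W_m$ exactly when the corresponding facets of $Q\times Q'$ meet. Hence the space $\mathcal U$ glued from copies of $Q\times Q'$ indexed by $W_m$ is the Davis complex. It is a contractible manifold \cite{Davis}.

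By Selberg's lemma, the image of $\Gamma_p\cap\Gamma_*$ in $W_m$ has a torsion-free subgroup $G$ of finite index. Let $\Gamma'$ be its preimage, and put $X=\mathcal U/G$. Since $a_kb_k$ has order $m$ in $W_m$, (1) holds. Property (2) follows from Lemma \ref{planes} and Proposition \ref{sparse}. Both persist when $G$ is replaced by a subgroup of finite index.

For $m\ge7$ the diagram of $W_m$ has no irreducible affine subdiagram of rank at least three. Such a Coxeter group is virtually compact special \cite{CM,HW}. Virtually compact special groups are good in the sense of Serre \cite{Schreve,MZ}. In particular, every class in $H^2(G;\ZZ/2)=H^2(X;\ZZ/2)$ vanishes on some subgroup of finite index. After passing to such a subgroup, $S$ is null-homologous modulo $2$. Linking number with $S$ modulo $2$ then defines the covering in (3).
\end{proof}

\begin{rem}\label{smooth}\rm
The manifold $M$ has two descriptions. It is a branched covering of $X_0$. It is also obtained from a branched double covering of the compact core of $\HH^4/\Gamma'$, by filling the $\theta$-circles on the boundary with discs. These descriptions give the same PL manifold. Indeed, the map of Lemma \ref{poly} is PL on the truncated polytopes and matches the branch surfaces and the meridian classes, and the boundary circle fibrations are determined up to isotopy by the classes of their fibres \cite{Wald}. A PL $4$-manifold has a unique smoothing up to diffeomorphism \cite{Cerf,HM}. We may therefore use the first description for the symplectic form and the second for the metric.
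\end{rem}

\section{Symplectic forms and pinched metrics}

All our branch surfaces are Lagrangian, so the pulled-back symplectic form vanishes along them. The following lemma repairs this.

\begin{lem}\label{perturb}
Let $\omega_0$ be a closed $2$-form on a closed $4$-manifold $M$. Let $U\subset M$ be an open set with a complex structure $J$, and let $R=\bigcup R_i\subset U$ be a compact complex curve with smooth components and normal crossings. Suppose that

(1) $\omega_0$ is nondegenerate outside $R$;

(2) on $U$, the form $\omega_0$ is the real part of a $(2,0)$-form;

(3) some class $a\in H^2(M;\RR)$ is positive on every $R_i$.

\noindent Then $\omega_0+t\eta$ is symplectic for some closed $2$-form $\eta$ and all small $t>0$.
\end{lem}
\begin{proof}
By the Poincar\'e lemma, $a$ has a representative $\eta$ which is a K\"ahler form near each double point. By (3), each $R_i$ has a positive area form which has the same integral as $\eta|_{R_i}$ and agrees with it near the double points. The difference has a primitive vanishing near those points. Extend this primitive to a $1$-form on $M$ which vanishes near the other components, and add its differential to $\eta$. Now $\eta$ is positive on every $R_i$, and it is still K\"ahler on a neighbourhood $V$ of the double points.

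Cover $R\setminus V$ by finitely many holomorphic charts in which $R=\{w_j=0\}$. Choose cutoff functions $\chi_j\ge0$ in these charts with $\sum\chi_j>0$ on $R\setminus V$. At points of $R$ the exact form $\beta=\sum i\partial\bar\partial(\chi_j|w_j|^2)$ equals $\sum\chi_j\, i\,dw_j\wedge d\bar w_j$. It is semipositive there, and along $R\setminus V$ it is positive on all complex lines except $TR$. Add a large multiple of $\beta$ to $\eta$. By compactness we get $\eta(v,Jv)>0$ for all $v\ne0$ at points of $R$, hence on a neighbourhood $U'\subset U$ of $R$.

By (2), $\omega_0(v,Jv)=0$. So $\omega_0+t\eta$ tames $J$ on $U'$ for every $t>0$, and is nondegenerate there. On the compact set $M\setminus U'$ it is nondegenerate for small $t$, by (1).
\end{proof}

\begin{prop}\label{symp}
The manifold $M$ of Proposition \ref{cover} is symplectic for both orientations.
\end{prop}
\begin{proof}
Orient $\Sigma$ and $\Sigma'$ in any way, and let $dA$, $dA'$ be their area forms. Near a wall, let $t$ be the hyperbolic sine of the signed distance, using the coorientation of Lemma \ref{surface}. Let $s$ be the arc length of the foot point, directed so that $dA=ds\wedge dt$. Diagonals of the same type cross the wall along lines $s={\rm const}$.

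A diagonal $\delta$ passes both of its crossings in the direction of increasing $t$. So it has oriented collar coordinates $(s_1,t_1)$, with $s_1$ circle-valued and $\delta=\{t_1=0\}$, which equal $(t,-s)$ up to constants near both crossings. Replace $t_1$ by the integral of the area density from $0$ to $t_1$. This changes nothing near the crossings and gives $dA=ds_1\wedge dt_1$. Make the same choices on $\Sigma'$.

Near a component of $L$ and near a good torus, respectively, use the complex coordinates
$$
(z,w)=(s+is',\ t-it'),\qquad (z_1,w_1)=(s_1-is_1',\ t_1+it_1').
$$
The tori are $\{w=0\}$ and $\{w_1=0\}$, and
$$
dA+dA'={\rm Re}(dz\wedge dw),\qquad dA+dA'={\rm Re}(dz_1\wedge dw_1).
$$
Near a crossing of the two tori we have $(z_1,w_1)=(w,-z)$ up to constants. So the two complex structures agree there.

Let $f:M\to X\to X_0$ be the composite covering, and let $R\subset M$ be the preimage of $L'\cup S$. Different good tori may meet in $X_0$, but the components of $S$ are disjoint. Hence these charts lift to a single complex structure on a thin neighbourhood of $R$. Its local coordinates are obtained by taking an $(m/2)$-th root of $w$ along $L'$ and a square root of $w_1$ along $S$. The curve $R$ has smooth components and normal crossings. The form $\omega_0=f^*(dA+dA')$ satisfies (1) and (2) of Lemma \ref{perturb}.

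Near a component $R_i$, the holomorphic function $w\circ f$ or $w_1\circ f$ has divisor a positive multiple of $R_i$. So $R_i\cdot R_i=0$. By Proposition \ref{cover}(2), $R_i$ meets another component, and all intersections are positive. Thus the Poincar\'e dual of $\sum[R_i]$ satisfies (3). We obtain a symplectic form inducing the orientation pulled back from $X_0$. Reversing the orientation of $\Sigma'$ gives the other one.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main1}.}
By Proposition \ref{symp} and rescaling, it suffices to choose $\rho_0$ and $p$ so that $M$ has a metric with curvature as close to $-1$ as we wish. We construct an orbifold metric $g$ on $X$ with cone angle $\pi$ along $S$. Its lift to $M$ is smooth.

Fix a small $\nu>0$. Choose $\tau_0>0$ and a smooth function $\kappa:\RR\to[\frac12,1]$ with
$$
\kappa=\tfrac12\ \text{ on }(-\infty,0],\qquad \kappa=1\ \text{ on }[\tau_0,\infty),\qquad |\kappa'|,\ |\kappa''|\le\nu .
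$$
Define $\rho_0$ by $\sinh\rho_0=e^{\tau_0}$. This fixes $\Gamma$, the horoballs, $c$ and $m_0$. Only $p$ will vary from now on.

\medskip
\emph{Step 1: smoothing along $S$.} In Fermi coordinates about $\Pi\in\mathcal P$,
$$
g_\HH=d\rho^2+\cosh^2\!\rho\; g_\Pi+\sinh^2\!\rho\;d\psi^2 .
$$
Outside the horoballs $\{u>1\}$, replace $g_\HH$ on each tube $\rho\le\rho_0$ by
\begin{equation}\label{gt}
g=g_\HH+\big(\kappa(\tau)^2-1\big)\sinh^2\!\rho\;d\psi^2,
\end{equation}
where $\tau=\log\sinh\rho$. The tubes are disjoint there by Proposition \ref{sparse}(2).

In $B_\xi$ only the planes $\{x=x_0\}$, $x_0\in E_\xi$, matter. For such a plane, $\psi$ is the polar angle about $x_0$, and $\sinh\rho=se^{-u}$ with $s=|x-x_0|$. Put
$$
u_1=\tfrac12\log p,\qquad u_2=\tfrac34\log p,\qquad b_\infty=\log(cp/4)-\tau_0 .
$$
For large $p$ there is a smooth function $b$ on $[0,u_1]$ with
$$
b(u)=u\ \text{ for }u\le1,\qquad b=b_\infty\ \text{ near }u_1,\qquad u\le b(u)\le b_\infty,\qquad |b'|,\ |b''|\le3 .
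$$
On $0\le u\le u_1$, define $g$ by (\ref{gt}) with
$$
\tau=\log s-b(u)=\log\sinh\rho+u-b(u).
$$
This agrees with the earlier definition for $u\le1$. The modification is supported in the discs $s\le cp/4$, which are disjoint by Proposition \ref{sparse}(3).

Where $\tau<0$, the metric $g$ is hyperbolic with cone angle $\pi$ along $\Pi$. Consider a point $y$ with $\tau\ge0$, so that $\sinh\rho\ge1$. Let $g_0$ be given by (\ref{gt}) with the constant $\kappa_0=\kappa(\tau(y))$ in place of $\kappa(\tau)$. Rescaling $\psi$ is a local isometry from $g_0$ to $g_\HH$ which preserves $\rho$ and $u$. We have
$$
g-g_0=\big(\kappa(\tau)^2/\kappa_0^2-1\big)\,\zeta^2,\qquad \zeta=\kappa_0\sinh\rho\;d\psi .
$$
Since $\sinh\rho\ge1$, the first two $g_0$-covariant derivatives of $\tau$ and of the unit covector $\zeta$ are bounded by absolute constants. So the $2$-jet of $g-g_0$ at $y$ is $O(\nu)$. Hence $|K+1|\le C\nu$ on the region treated so far, with an absolute constant $C$.

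\medskip
\emph{Step 2: changing the cross-section.} By Proposition \ref{cover}(1), in $X$ the coordinate $\theta$ has period $2\pi\ell p$, where $\ell>0$ is independent of $p$. Use $x/p$ and $\vartheta=\theta/(\ell p)\in\RR/2\pi\ZZ$ as coordinates. Near $u=u_1$ we then have
$$
g=du^2+p^2e^{-2u}\big(h_0+\ell^2d\vartheta^2\big).
$$
Here $h_0$ is an orbifold metric on the fixed torus $T_\xi=\RR^2/\Lambda_\xi$. Its cone points have angle $\pi$ and form the nonempty $c$-separated set $(E_\xi/p)/\Lambda_\xi$. It is Euclidean outside the discs of radius $c/4$ about these points. On each disc it is
$$
ds^2+\kappa\big(\log(4s/c)+\tau_0\big)^2s^2d\psi^2,
$$
which does not depend on $p$.

A torus with at least one cone point of order two is a hyperbolic orbifold. Let $h_1$ be a hyperbolic metric on this orbifold. We can choose it uniformly in $p$, as follows. By Proposition \ref{sparse}(1), we need to consider only finitely many fixed cusp points $\xi$. Pass to a sequence of primes along which each set of cone points has constant cardinality and converges. Identify the orbifolds with their limit by diffeomorphisms which tend to the identity and are translations near the cone points. Then $h_0$ converges smoothly, and we take a fixed $h_1$.

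Let $\chi:\RR\to[0,1]$ be smooth, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. For $u_1\le u\le u_2$ put
$$
g=du^2+p^2e^{-2u}\Big((1-t)(h_0+\ell^2d\vartheta^2)+t\,(h_1+d\vartheta^2)\Big),\qquad t=\chi\Big(\frac{u-u_1}{u_2-u_1}\Big).
$$
The metrics in the large bracket lie in a precompact set of smooth orbifold metrics. The first two derivatives of $t$ tend to zero as $p\to\infty$, and $pe^{-u}\ge p^{1/4}$. Near a point of height $u_*$, dilate an orbifold chart of the cross-section by $pe^{-u_*}$. In these coordinates $g$ is $C^2$-close to $du^2+e^{-2(u-u_*)}g_E$, where $g_E$ has constant coefficients. The latter metric is hyperbolic. So $K\to-1$ uniformly on this region.

\medskip
\emph{Step 3: closing the cusp.} Put $r=\log(2p)-u$, so that $p^2e^{-2u}=e^{2r}/4$. For $u_2\le u\le\log(2p)$ set
$$
g=dr^2+\Big(\frac{e^r+\chi(u-u_2)e^{-r}}2\Big)^2h_1+\Big(\frac{e^r-\chi(u-u_2)e^{-r}}2\Big)^2d\vartheta^2 .
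$$
For $u\ge u_2+1$ this is $dr^2+\cosh^2\! r\;h_1+\sinh^2\! r\;d\vartheta^2$. It has curvature $-1$ and fills the $\vartheta$-circles smoothly at $r=0$. On $[u_2,u_2+1]$ the metric differs from this hyperbolic metric by $O(e^{-2r})=O(p^{-1/2})$ in $C^2$.

On each cusp the metric is invariant under $p\Lambda_\xi$ and under all translations in $\theta$. So it descends to the corresponding end of $\HH^4/\Gamma'$, and it extends over the filling. We have obtained the required orbifold metric on $X$, with $|K+1|\le C\nu+o(1)$ as $p\to\infty$. Take $\nu$ small, then $p$ large, and set $M_\varepsilon=M$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main2}.}
Collapsing each torus of $L'$ to a point maps $X$ with degree one onto the end compactification of $\HH^4/\Gamma'$. Since $\Gamma'\subset\Gamma_*$, Lemma \ref{dom} shows that $M_\varepsilon$ dominates $\mathcal R$. Let $Y$ be a closed connected oriented $4$-manifold. By Proposition \ref{gai}, a finite covering of $\mathcal R$ dominates $Y$. Pull this covering back to $M_\varepsilon$. Some component of the pull-back dominates $Y$, and the symplectic forms and the metric lift to it. \qed

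\medskip
\noindent{\bf Proof of Corollary \ref{main3}.}
Asphericity follows from the Cartan--Hadamard theorem. By \cite[0.1.B]{Gromov}, the lifted symplectic form has a bounded primitive, which is the definition of symplectic hyperbolicity. Since $M_\varepsilon$ dominates $\Sigma\times\Sigma'$, we have $b^\pm(M_\varepsilon)>1$. By Taubes \cite{Taubes}, the Seiberg--Witten invariant of the canonical class is $\pm1$ for each orientation.

Suppose that a compact K\"ahler surface dominates $M_\varepsilon$. By Theorem \ref{main2}, one of its finite coverings dominates a closed oriented real hyperbolic $4$-manifold. This is impossible, because a map from a compact K\"ahler manifold to a closed real hyperbolic manifold is trivial on real homology in degrees above two (Sampson; see Carlson--Toledo \cite{CT}). \qed

\end{document}
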